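\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\runs}{runs}
\DeclareMathOperator{\dist}{dist}

\title{Fault-Tolerant Paths and Flows in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In network design with non-uniform faults, only some arcs of the input graph are liable to fail. Adjiashvili, Hommelsheim, M\"uhlenthaler and Schaudt gave a $2$-approximation for the cheapest subgraph that retains a fixed number $\ell$ of disjoint $s$-$t$ paths after one fault, and a $k$-approximation for the cheapest subgraph that retains one path after $k$ faults. They asked for the complexity of these problems for fixed $\ell$ and $k$. We show that both can be solved exactly in deterministic polynomial time, for arbitrary non-negative costs. The same holds for $\ell$ paths and $k$ faults together, and for any fixed number of terminal pairs. In particular, survivable network design in directed graphs is polynomial-time solvable whenever the total requirement is bounded. This extends a theorem of Feldman and Ruhl to higher connectivity and answers a question of Cheriyan, Laekhanukit, Naves and Vetta.
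\end{abstract}

\section{Introduction}\label{sec:intro}

If every arc of a network may fail, then a cheapest fault-tolerant connection between two vertices is a minimum-cost flow. This is no longer true once some arcs are safe, because a safe arc can carry several paths and is paid for only once. Adjiashvili, Hommelsheim, M\"uhlenthaler and Schaudt~\cite{AHMS}, continuing work of Adjiashvili~\cite{Adj}, studied the following two problems of this kind.

\begin{framed}
\noindent\begin{tabular}{lp{0.78\linewidth}}
\multicolumn{2}{l}{\textit{Fault-Tolerant Path (FTP) and Fault-Tolerant Flow (FTF)}}\\
\textbf{Instance:} & a digraph $D=(V,A)$ with arc costs, terminals $s$ and $t$, vulnerable arcs $M\subseteq A$, and a positive integer $k$ (for FTP) or $\ell$ (for FTF).\\
\textbf{Task:} & Find a cheapest $S\subseteq A$ that keeps an $s$-$t$ path after the loss of at most $k$ arcs of $M$ (FTP), or keeps $\ell$ arc-disjoint $s$-$t$ paths after the loss of at most one arc of $M$ (FTF).
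\end{tabular}
\end{framed}

Both problems are NP-hard when $k$ and $\ell$ are part of the input, and both are polynomial-time solvable for $k=\ell=1$. Their complexity for fixed $k\ge2$ and fixed $\ell\ge2$ was left open in~\cite{AHMS}.

We treat them as special cases of one problem. A \emph{demand of width $r$} is a tuple $(s,t;M_1,\dots,M_r)$, where $s\neq t$ are vertices and $M_1,\dots,M_r$ are arbitrary subsets of $A$. A \emph{failure} of this demand is a set $Z=Z_1\cup\dots\cup Z_r$ with $Z_a\subseteq M_a$ and $|Z_a|\le1$ for all $a$. An arc set $S$ \emph{satisfies} the demand if $S\setminus Z$ contains an $s$-$t$ path for every failure $Z$.

\begin{framed}
\noindent\begin{tabular}{lp{0.78\linewidth}}
\multicolumn{2}{l}{\textit{Fault-Tolerant Network (FTN)}}\\
\textbf{Instance:} & a digraph $D=(V,A)$ with arc costs, and $h$ demands of width $r$.\\
\textbf{Task:} & Find a cheapest $S\subseteq A$ that satisfies all demands.
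\end{tabular}
\end{framed}

FTP is the case of one demand with $k$ copies of $M$. By Menger's theorem, FTF is the case of one demand with one copy of $M$ and $\ell-1$ copies of $A$.

\subsection{Results}

Throughout, costs are non-negative rationals encoded in binary. Our main result is the following.

\begin{theorem}\label{thm:main}
For all fixed $h$ and $r$, there is a deterministic polynomial-time algorithm that solves FTN exactly. In particular, FTF is polynomial-time solvable for every fixed $\ell$, and FTP is polynomial-time solvable for every fixed $k$.
\end{theorem}

For fixed parameters, this replaces the approximation factors $2$ and $k$ of~\cite{AHMS} by $1$. The theorem also covers $\ell$ disjoint paths under $k$ faults, as well as directed survivable network design with bounded total requirement; see Corollary~\ref{cor:apps}. The latter includes the two directed Steiner problems whose open status was presented in~\cite{AHMS} as an obstacle to an exact algorithm for FTF.

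The degree of our polynomial is large. For FTP it is $2^{O(k^2)}$. It has to grow with $k$ unless $\mathsf{FPT}=\mathsf{W[1]}$, by a result of~\cite{BFGM}.

The difficulty for a dynamic program is that a cheapest replacement for one part of an optimal solution $H$ may use arcs that another part needs. This cannot happen if the part is induced by a vertex set $W$ and the replacement is confined to $W$. We therefore look for a polynomial family of vertex sets, computable without knowing $H$, that is rich enough to take $H$ apart along small boundaries.

The family consists of intersections of a bounded number of balls in residual graphs of minimum-cost flows. To show that it suffices, we write $H$ as a union of boundedly many paths. We then distribute the cost of $H$ among these paths so that no stretch of a path can be bypassed many times for much less than its share. The share accumulated along a path serves as a clock. Balls can cut $H$ into pieces on which every clock varies little, and each such piece is covered by boundedly many pieces that are finer or meet fewer paths.

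\subsection{Related Work}

Besides the results mentioned above, \cite{AHMS} contains exact algorithms for FTP on series-parallel graphs, for FTP with fixed $k$ on acyclic digraphs, and for the augmentation version of FTF with fixed $\ell$. Bentert, Fomin, Golovach and Morelle~\cite{BFGM} classified FTP under a range of parameters. The one question remaining in their classification is whether FTP is in $\mathsf{XP}$ or para-NP-hard with respect to $k$. Theorem~\ref{thm:main} shows that it is in $\mathsf{XP}$.

In undirected graphs, the problem of keeping $\ell$ disjoint paths after $k$ faults is known as $(\ell,k)$-Flex-ST. Chekuri and Jain~\cite{CJ} were motivated by the conjecture that it has a constant-factor approximation for all fixed parameters. They obtained the factor $(\ell+k)^{O(\ell)}$ under the condition $\ell+k>\ell k/2$. Our algorithm is exact and needs no such condition.

Feldman and Ruhl~\cite{FR} showed that a fixed number of terminal pairs in a digraph can be connected optimally in polynomial time. Cheriyan, Laekhanukit, Naves and Vetta~\cite{CLNV} studied higher requirements from a root. They solved the case of bounded total requirement on acyclic digraphs, and left it open on general digraphs even for two terminals with requirements one and two. Chitnis et al.~\cite{CEHKKS} solved a two-terminal problem in which arcs may be bought repeatedly, with a fixed number of paths in one direction and a single path in the other. Feldmann, Mukherjee and van Leeuwen~\cite{FML} proved that the rooted directed problem with all requirements equal to two is $\mathsf{W[1]}$-hard when parameterized by the solution size.

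Our proofs rely only on linear programming duality and basic facts about flows~\cite{Sch}. Cutting along a ball of random radius is a standard device from region growing~\cite{GVY,LR}. Dynamic programming over regions that a solution crosses few times is familiar from Arora's approximation scheme~\cite{Aro}. In our setting the optimal solution need not be modified, so nothing is lost.

\subsection{Notation}

Let $n=|V|$ and $m=|A|$. Parallel arcs are allowed. Paths are directed and simple, and we identify them with their arc sets when convenient. For $S\subseteq A$ and $W\subseteq V$, we write $V(S)$ for the set of ends of arcs in $S$, and $S[W]$ for the set of arcs of $S$ with both ends in $W$. For a function $g$ on $V$ we abbreviate $\{v\in V: g(v)\le x\}$ by $\{g\le x\}$.

Scale the given costs to integers $w(e_1),\dots,w(e_m)$ and put $c(e_i)=2^mw(e_i)+2^{i-1}$. Then $c$ is positive and integral, distinct arc sets have distinct costs, and an optimal solution for $c$ is optimal for $w$. From now on, cost refers to $c$. Feasibility of an arc set can be tested by enumerating all failures. We assume that $A$ is feasible and denote the unique optimal solution by $H$. We let $c^\circ(e)=0$ for $e\in H$ and $c^\circ(e)=c(e)$ otherwise.

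We assume $h,r\ge1$ and use the following constants, which depend only on $h$ and $r$:
\begin{gather*}
R=h(r+1)^{r^2+1},\qquad K=2r+3,\qquad \Gamma=2^{(r+1)R+1},\qquad E=RK,\qquad C=4R\Gamma K,\\
\Delta=8R(4E+2)+2R(16C+8E),\qquad p=R+2R\Delta,\qquad q=5^R+2R.
\end{gather*}
Statements marked $(\ast)$ are proved in the appendix.

\subsection{Organization}

Section~\ref{sec:structure} analyzes the optimal solution. We cover it by paths in Section~\ref{sec:paths}, construct the clocks in Section~\ref{sec:clocks}, relate them to balls in Section~\ref{sec:balls}, and obtain a recursive cover in Section~\ref{sec:cover}. Section~\ref{sec:dp} gives the algorithm, and Section~\ref{sec:apps} applies it to other problems. Section~\ref{sec:conclusions} lists open questions.

\section{Structure of Optimal Solutions}\label{sec:structure}

Of the objects in this section, the algorithm computes only the balls. All others are used in the analysis alone.

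\subsection{Covering by Few Paths}\label{sec:paths}

Feasibility for FTP is certified by $k+1$ paths that share no vulnerable arc. General demands also have certificates of bounded size.

\begin{lemma}[$\ast$]\label{lem:paths}
If $S$ satisfies a demand $(s,t;M_1,\dots,M_r)$, then $S$ contains a family of at most $(r+1)^{r^2+1}$ $s$-$t$ paths such that every failure is disjoint from one of them.
\end{lemma}

Apply the lemma to $H$ and each demand, and list the resulting paths as $P_1,\dots,P_R$, with repetitions if necessary. Their union is feasible and costs are positive, so
\[
H=P_1\cup\dots\cup P_R .
\]
We fix these paths for the rest of the paper.

\subsection{Bypasses and Clocks}\label{sec:clocks}

Let $I$ be a subpath of $P_j$ from $u$ to $v\neq u$. A \emph{$j$-bypass} of $I$ is a family of $K$ arc-disjoint paths in $D$, each of which starts on $P_j$ at or before $u$ and ends on $P_j$ at or after $v$. These paths may use arcs of $H$. Let $\beta_j(I)$ be the least total $c^\circ$-cost of a $j$-bypass of $I$, or $\infty$ if there is none. The optimality of $H$ implies that its arcs cannot be bypassed cheaply on all paths at once.

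\begin{lemma}\label{lem:exchange}
Let $L\subseteq H$ and $Q\subseteq A\setminus H$. Suppose that, for every $j$, every arc of $L\cap P_j$ has a $j$-bypass contained in $H\cup Q$. Then $c(Q)\ge 2c(L)/\Gamma$.
\end{lemma}

\begin{proof}
We construct a random feasible solution. Fix $j$, and let $s$ and $t$ be the first and last vertex of $P_j$. Form a network in which the arcs of $(H\cup Q)\setminus P_j$ have capacity one, while the arcs of $P_j\setminus L$ and reversed copies of all arcs of $P_j$ have infinite capacity.

Consider a set $U$ with $s\in U$, $t\notin U$ and finite outgoing capacity. Because of the reversed arcs, $U$ meets $P_j$ in an initial segment. The unique arc $e$ of $P_j$ that leaves $U$ belongs to $L$. All $K$ paths of its bypass leave $U$, and at most one of them uses $e$. So the cut has capacity at least $K-1=2r+2$. Hence the network contains $s$-$t$ paths $F_1,\dots,F_{2r+2}$, no two of which share an arc of capacity one.

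Cut $F_i$ at the vertices of $P_j$. Each piece is either a single arc of infinite capacity or consists of arcs of capacity one. A piece of the second kind that leads from a vertex $x$ to a later vertex $y$ of $P_j$ is a \emph{detour}, and its \emph{span} is the subpath of $P_j$ from $x$ to $y$. Every $e\in L\cap P_j$ lies in a span, since $F_i$ has to get from the part of $P_j$ before $e$ to the part after $e$, and no arc of infinite capacity does so.

Choose an inclusion-wise minimal set of detours of $F_i$ whose spans cover $L\cap P_j$, and number them in their order along $P_j$. By minimality, the spans with odd numbers are pairwise arc-disjoint, and so are those with even numbers. Replacing the odd spans or the even spans of $P_j$ by their detours gives two $s$-$t$ walks in $H\cup Q$. Every arc of $L\cap P_j$ is missed by at least one of the two.

Now select $\{F_1,\dots,F_{r+1}\}$ or $\{F_{r+2},\dots,F_{2r+2}\}$ uniformly at random. For each selected path, choose one of its two walks, uniformly and independently. Let $S_j$ be the union of the $r+1$ chosen walks. An arc of $L\cap P_j$ is absent from $S_j$ with probability at least $2^{-(r+1)}$. An arc of $L\setminus P_j$ lies on at most one $F_i$, so it is absent with probability at least $1/2$.

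Do this independently for all $j$ and let $S=S_1\cup\dots\cup S_R$. To see that $S$ is feasible, consider a failure $Z$ of some demand. It is disjoint from some path $P_j$ of that demand. Each of its at most $r$ arcs then lies on at most one of the $r+1$ walks forming $S_j$, so one walk survives. Therefore
\[
c(H)\le\mathbb{E}[c(S)]\le c(H)+c(Q)-2^{-(r+1)R}c(L),
\]
which is the claim.
\end{proof}

We use this to divide the cost of each arc among the paths through it.

\begin{lemma}\label{lem:clocks}
There are functions $\mu_j:P_j\to\mathbb{R}_{\ge0}$, for $1\le j\le R$, such that
\begin{enumerate}
\item[(i)] $\sum_{j:\,e\in P_j}\mu_j(e)\ge c(e)$ for every $e\in H$, and
\item[(ii)] $\mu_j(I)\le\Gamma\beta_j(I)$ for every $j$ and every subpath $I$ of $P_j$ with at least one arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all $\mu$ that satisfy (ii) and $0\le\mu_j(e)\le c(e)$. They form a non-empty compact set. Call $\sum_j\mu_j(e)/c(e)$ the \emph{ratio} of $e\in H$. Choose $\mu$ so that the least ratio $\eta$ is maximum and, subject to this, the set $L$ of arcs of ratio $\eta$ is smallest. Suppose that $\eta<1$.

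Call a subpath of $P_j$ \emph{tight} if (ii) holds with equality. We claim that each $e\in L\cap P_j$ lies in a tight subpath $I$ of $P_j$ with $\mu_j(I\setminus L)=0$. If not, multiply $\mu_j$ on $P_j\setminus L$ by a factor slightly below one. The ratios outside $L$ stay above $\eta$, and no subpath of $P_j$ containing $e$ remains tight. We can then increase $\mu_j(e)$ slightly. This increases $\eta$ or shrinks $L$, a contradiction.

For each $j$, take an inclusion-wise minimal family $\mathcal I_j$ of such tight subpaths that covers $L\cap P_j$. Each arc lies in at most two members of $\mathcal I_j$. For all $j$ and $I\in\mathcal I_j$ take a bypass attaining $\beta_j(I)$, and let $Q$ consist of the arcs of these bypasses that are not in $H$. Then
\[
\Gamma c(Q)\le\sum_j\sum_{I\in\mathcal I_j}\mu_j(I)\le2\sum_j\mu_j(L\cap P_j)=2\eta\,c(L)<2c(L),
\]
contrary to Lemma~\ref{lem:exchange}.
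\end{proof}

Fix such functions. The \emph{$j$-time} of a vertex $v$ of $P_j$ is the $\mu_j$-length of the part of $P_j$ before $v$. Let $W\subseteq V$, and suppose that for every $j$ the $j$-times of the vertices in $W\cap V(P_j)$ lie in an interval of length $x$. Then (i) gives
\begin{equation}\label{eq:mass}
c(H[W])\le\sum_j\mu_j(P_j[W])\le Rx .
\end{equation}

\subsection{Potentials and Balls}\label{sec:balls}

A \emph{potential} is a function $\pi:V\to[0,1]$. Its \emph{excess} at scale $\delta>0$ is
\[
\ex_\delta(\pi)=\sum_{uv\in A}\max\{0,\ \pi(v)-\pi(u)-c^\circ(uv)/\delta\}.
\]
Along any arc, the pointwise maximum or minimum of several potentials increases by no more than one of them does. Its excess is therefore at most the sum of their excesses. Property (ii) and duality allow us to separate early from late vertices of a path by a potential of small excess.

\begin{lemma}[$\ast$]\label{lem:potential}
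Let $1\le j\le R$, $\theta\in\mathbb{R}$, $d>0$ and $\delta=d/(\Gamma K)$. There is a potential $\pi$ with $\ex_\delta(\pi)\le K$ that equals $0$ at all vertices of $P_j$ of $j$-time at most $\theta$, and equals $1$ at all vertices of $P_j$ of $j$-time at least $\theta+d$.
\end{lemma}

These potentials depend on $H$. We approximate their level sets by sets that do not.

\begin{definition}
Let $b\in\mathbb{Z}^V$ with $\sum_v|b_v|\le2p$, and suppose that some arc set has out-degree minus in-degree equal to $b_v$ at every vertex $v$. Let $\Phi_b$ be the cheapest such set. Let $D_b$ arise from $D$ by reversing the arcs of $\Phi_b$ and giving them length $0$, while every other arc $e$ has length $c(e)$. A \emph{ball} is a set of the form
\[
\{v:\dist_{D_b}(N,v)\le x\}\qquad\text{or}\qquad\{v:\dist_{D_b}(v,N)\le x\},
\]
where $b$ is as above, $N\subseteq V$, $|N|\le p$ and $x\in\mathbb{R}_{\ge0}$.
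\end{definition}

The set $\Phi_b$ is a minimum-cost flow with unit capacities. For given $b$ and $N$, varying $x$ produces at most $n+1$ sets of each form. Hence there are $n^{O(p)}$ balls, and they can be listed in polynomial time.

A \emph{run} of $W\subseteq V$ is a maximal subpath of some $P_j$, possibly a single vertex, all of whose vertices lie in $W$. Let $\runs(W)$ be the number of runs, counted separately for each $j$. Thus $\runs(V)=R$, and at most $\runs(W)$ arcs of $H$ leave $W$.

\begin{lemma}[$\ast$]\label{lem:round}
Let $W\subseteq V$ with $\runs(W)\le p-\Delta$. Let $\varphi$ and $\psi$ be potentials of excess at most $E$ at scale $\delta$, and put $g=\max\{\varphi,1-\psi\}$. Suppose that $c(H[W\cap\{g<1\}])\le C\delta$. Then there are balls $B^+$ and $B^-$ such that $W'=W\cap B^+\cap B^-$ satisfies
\[
V(H)\cap W\cap\{g\le\tfrac12\}\ \subseteq\ W'\ \subseteq\ \{g<1\}
\qquad\text{and}\qquad \runs(W')\le\runs(W)+\Delta .
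\]
\end{lemma}

The idea is that the relevant part of $H$ consists of few subpaths of total cost $O(\delta)$, so it is close to a small set $N$ of centers. It has only few disjoint short paths to the vertices where $\varphi$ is large, and reversing a suitable minimum-cost flow removes all such paths.

\subsection{A Recursive Cover}\label{sec:cover}

For $0\le i\le2R$, an \emph{$i$-region} is a set $W$ that is an intersection of at most $2i$ balls and has $\runs(W)\le R+i\Delta$. The empty intersection $V$ is a $0$-region. For $i<2R$, every $i$-region is also an $(i+1)$-region, and Lemma~\ref{lem:round} applied to an $i$-region yields an $(i+1)$-region. We refer to $2R$-regions simply as \emph{regions}. They have at most $p$ runs.

\begin{definition}
The \emph{constructible} regions form the smallest class that contains every region $W$ such that either $H[W]=\emptyset$, or $V(H)\cap W$ is contained in the union of at most $q$ members of the class.
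\end{definition}

The covering regions may overlap, and they need not be subsets of $W$. This freedom lets us discard old balls when passing to a finer scale, so that descriptions stay bounded however deep the recursion is.

\begin{proposition}\label{prop:cover}
The region $V$ is constructible.
\end{proposition}

\begin{proof}
We show by induction on $\nu=0,\dots,R$ that every $2(R-\nu)$-region $W$ that contains vertices of at most $\nu$ of the paths $P_1,\dots,P_R$ is constructible. The case $\nu=R$ gives the proposition. Let $J$ be the set of indices of the paths that meet $W$. If $J=\emptyset$, then $H[W]=\emptyset$. So assume $J\ne\emptyset$, and hence $\nu\ge1$.

For $d>0$, a \emph{$d$-cell} is a $(2(R-\nu)+1)$-region $B\subseteq W$ such that, for each $j\in J$, the $j$-times of the vertices in $B\cap V(P_j)$ lie in a closed interval of length $2d$. If $2dR<1$, then every $d$-cell $B$ has $H[B]=\emptyset$ by~\eqref{eq:mass}, and so is constructible. If $d$ is large, then $W$ is itself a $d$-cell. It therefore suffices to assume that all $d$-cells are constructible and to deduce the same for a $2d$-cell $B$.

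Let the $j$-times in $B$ lie in $[\theta_j,\theta_j+4d]$. Put $\delta=d/(\Gamma K)$, so that $C\delta=4dR$. For $j\in J$ and $-1\le i\le4$, Lemma~\ref{lem:potential} gives a potential $\pi_{j,i}$ with $\ex_\delta(\pi_{j,i})\le K$ that is $0$ at $j$-times at most $\theta_j+id$ and $1$ at $j$-times at least $\theta_j+(i+1)d$. We construct regions of two kinds.

\emph{Finer cells.} For each $(i_j)_{j\in J}\in\{-1,\dots,3\}^J$ let
\[
\varphi=\max_{j\in J}\pi_{j,i_j+1},\qquad\psi=\min_{j\in J}\pi_{j,i_j}.
\]
Both have excess at most $RK=E$. For $j\in J$, a vertex of $P_j$ with $\varphi<1$ and $\psi>0$ has $j$-time between $\theta_j+i_jd$ and $\theta_j+(i_j+2)d$. By~\eqref{eq:mass} we may apply Lemma~\ref{lem:round} to $W$, $\varphi$ and $\psi$. Since we apply it to $W$ and not to $B$, the result is a $(2(R-\nu)+1)$-region. It is thus a $d$-cell, and hence constructible. It contains every $v\in V(H)\cap W$ with
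\begin{equation}\label{eq:core}
\pi_{j,i_j}(v)\ge\tfrac12\ge\pi_{j,i_j+1}(v)\qquad\text{for all }j\in J.
\end{equation}

\emph{Regions that miss a path.} We have $c(H[B])\le C\delta$ by~\eqref{eq:mass}. For each $j\in J$, apply Lemma~\ref{lem:round} to $B$, once with $(\varphi,\psi)=(\pi_{j,-1},1)$ and once with $(\varphi,\psi)=(0,\pi_{j,4})$. Both results are $2(R-\nu+1)$-regions contained in $B$. Neither meets $P_j$, because $\pi_{j,-1}=1$ and $\pi_{j,4}=0$ on $B\cap V(P_j)$. By the induction hypothesis for $\nu-1$, both are constructible. Together they contain every $v\in V(H)\cap B$ with $\pi_{j,-1}(v)\le\frac12$ or $\pi_{j,4}(v)\ge\frac12$.

Suppose that $v\in V(H)\cap B$ lies in no region of the second kind. Then $\pi_{j,-1}(v)>\frac12>\pi_{j,4}(v)$ for all $j\in J$, so~\eqref{eq:core} holds for some choice of the indices $i_j$. Thus $V(H)\cap B$ is covered by at most $5^R+2R=q$ constructible regions.
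\end{proof}

\section{Exact Algorithms}\label{sec:algorithms}

\subsection{The Dynamic Program}\label{sec:dp}

Let $(s_i,t_i;M_{i,1},\dots,M_{i,r})$ be the $i$-th demand. Let $T\subseteq W\subseteq V$ and $S\subseteq A[W]$. The \emph{$(W,T)$-profile} of $S$ is the set of all triples $(i,\Lambda,\mathcal R)$ that arise as follows. Choose a demand $i$, a set $\Lambda\subseteq\{1,\dots,r\}$, and sets $Z_a\subseteq M_{i,a}\cap A[W]$ with $|Z_a|\le1$ for $a\in\Lambda$. Then let $\mathcal R\subseteq T\times T$ be the reachability relation of $S\setminus\bigcup_{a\in\Lambda}Z_a$, restricted to $T$. A profile can be computed in polynomial time. For given $W$ and $T$ with $|T|\le2p$, the number of possible profiles is bounded in terms of $h$ and $r$.

For a region $W$, let $T_W$ be the set of end vertices of its runs. Then $|T_W|\le2p$. Moreover, $T_W$ contains every terminal in $W$ and every vertex of $W$ incident with an arc of $H\setminus A[W]$.

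\begin{lemma}\label{lem:replace}
Let $W$ be a region. Among all subsets of $A[W]$ with the same $(W,T_W)$-profile as $H[W]$, the set $H[W]$ is the unique cheapest one.
\end{lemma}

\begin{proof}
Let $S$ be such a subset. Since $H$ is the unique optimal solution, it is enough to show that $(H\setminus A[W])\cup S$ is feasible.

Let $Z=Z_1\cup\dots\cup Z_r$ be a failure of demand $i$, and let $\Lambda=\{a:Z_a\subseteq A[W]\}$. As the profiles agree, we can change the sets $Z_a$ with $a\in\Lambda$ to obtain a failure $Z'$ with two properties: $Z'$ agrees with $Z$ outside $A[W]$, and $H[W]\setminus Z'$ has the same reachability relation on $T_W$ as $S\setminus Z$. Take an $s_i$-$t_i$ path in $H\setminus Z'$. Each of its maximal subpaths consisting of arcs of $A[W]$ has both ends in $T_W$, so it can be replaced by a path in $S\setminus Z$. The resulting walk lies in $(H\setminus A[W])\cup S$ and avoids $Z$.
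\end{proof}

Let $\mathcal W$ be the family of all intersections of at most $4R$ balls. It contains all regions. Algorithm~\ref{alg:main} maintains a table with at most one arc set for each triple consisting of a set $W\in\mathcal W$, a set $T\subseteq W$ with $|T|\le2p$, and a $(W,T)$-profile.

\begin{algorithm}[ht]
\caption{Exact algorithm for FTN}\label{alg:main}
\begin{algorithmic}[1]
\STATE Compute $\mathcal W$ and start with an empty table.
\FOR{$|\mathcal W|$ rounds}
\STATE Let $\mathcal S$ consist of the sets in the table and the sets $\{e\}$ for $e\in A$.
\FORALL{$W\in\mathcal W$, $T\subseteq W$ with $|T|\le2p$, and unions $S$ of at most $q(p+1)$ members of $\mathcal S$}
\STATE Store $S[W]$ under $W$, $T$ and its $(W,T)$-profile, unless a cheaper set is stored there.
\ENDFOR
\ENDFOR
\RETURN the cheapest feasible set in the table
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
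Call a region $W$ \emph{solved} if $H[W]$ is stored under $W$, $T_W$ and its profile. By Lemma~\ref{lem:replace}, a region is solved as soon as $H[W]$ is considered for this entry, and it then stays solved. The regions with $H[W]=\emptyset$ are solved in the first round, by the empty union.

Suppose that $W$ is a region and that $V(H)\cap W$ is covered by at most $q$ solved regions $W_i$. Every arc of $H[W]$ has its tail in some $W_i$. So it either belongs to $H[W_i]$ or is one of the at most $p$ arcs of $H$ that leave $W_i$. The union $S$ of all these sets and arcs satisfies $H[W]\subseteq S\subseteq H$, and hence $S[W]=H[W]$. It is a union of at most $q(p+1)$ members of $\mathcal S$, so $W$ is solved after the next round.

Consequently, each round solves a new region as long as some constructible region is unsolved. After $|\mathcal W|$ rounds all constructible regions are solved. By Proposition~\ref{prop:cover}, the table then contains $H[V]=H$, and the algorithm returns it.

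The table has $n^{O(pR)}$ entries, up to a factor that depends only on $h$ and $r$. The running time is therefore a polynomial in the input size, of degree $O(p^2qR)=2^{O(rR)}$.
\end{proof}

The proof works with any known upper bound $R$ on the number of paths needed in Section~\ref{sec:paths}. For FTP we may take $r=k$ and $R=k+1$, which gives the degree $2^{O(k^2)}$.

\subsection{Consequences for Other Problems}\label{sec:apps}

Menger's theorem and standard gadgets express many connectivity requirements as demands.

\begin{corollary}[$\ast$]\label{cor:apps}
Consider a directed or undirected graph with non-negative edge costs, terminal pairs $(s_i,t_i)$ for $1\le i\le h$, and integers $\ell_i\ge1$ and $k_i\ge0$. If $h$ and all $\ell_i$ and $k_i$ are bounded by a constant, then for each of the following requirements a cheapest subgraph that meets it for all $i$ can be found in polynomial time.
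\begin{enumerate}
\item[(a)] There are $\ell_i$ edge-disjoint $s_i$-$t_i$ paths after the removal of any set of at most $k_i$ edges from a given set $M$.
\item[(b)] There is an $s_i$-$t_i$ flow of value $\ell_i$ with respect to given positive integer capacities.
\item[(c)] There are $\ell_i$ internally vertex-disjoint $s_i$-$t_i$ paths.
\end{enumerate}
\end{corollary}

Part (a) with $h=1$ solves $(\ell,k)$-Flex-ST for all fixed $\ell$ and $k$. With all $k_i=0$ it solves survivable network design with bounded total requirement. This answers the question of~\cite{CLNV}, and it covers the problems called 1-2-connected Directed 2 Steiner Tree and 2-connected Directed $k$ Steiner Tree (for fixed $k$) in~\cite{AHMS}. After adding parallel copies of each arc, it also covers the problem of~\cite{CEHKKS} with any fixed number of paths in both directions.

\section{Conclusions and Future Work}\label{sec:conclusions}

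Network design with safe and vulnerable arcs is polynomial-time solvable once the numbers of terminal pairs, paths and faults are all fixed. In digraphs, letting any one of the three grow makes the problem NP-hard, since it then contains Steiner Tree, FTF or FTP.

Our algorithm is far from practical, and the right exponent remains unknown. On acyclic digraphs FTP can be solved in time $n^{O(k)}$~\cite{AHMS}, and we do not know whether this is possible in general. Our method also does not improve the polynomial-time approximation guarantees when $k$ or $\ell$ is part of the input.

\appendix

\section{Proofs Omitted from Section~\ref{sec:paths}}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Let $M=M_1\cup\dots\cup M_r$. Let $\lambda$ be the least size of a subset of $M$ that meets all $s$-$t$ paths in $S$, or let $\lambda=r+1$ if there is no such subset of size at most $r$. The empty set is a failure, so $\lambda\ge1$. We show by downward induction on $\lambda$ that $(r+1)^{r(r+1-\lambda)+1}$ paths suffice.

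By the max-flow min-cut theorem, $S$ contains $s$-$t$ paths $F_1,\dots,F_\lambda$, not necessarily distinct, such that each arc of $M$ lies on at most one of them. If $\lambda=r+1$, then every failure misses one of these paths and we are done.

Let $\lambda\le r$. Give an arc of $M$ the label $i$ if it lies on $F_i$, and the label $0$ if it lies on none of the paths. For $\sigma\in\{0,\dots,\lambda\}^r$, let $M_a^\sigma$ be the set of arcs of $M_a$ with label $\sigma_a$. This defines at most $(r+1)^r$ demands $(s,t;M_1^\sigma,\dots,M_r^\sigma)$. The set $S$ satisfies all of them, and every failure of the original demand is a failure of one of them. It remains to show that each of them has a larger value of $\lambda$, for then we can take the union of the families given by induction.

Suppose that some $Z\subseteq\bigcup_aM_a^\sigma$ with $|Z|\le\lambda$ meets all $s$-$t$ paths in $S$. Then $Z=\{e_1,\dots,e_\lambda\}$, where $e_i$ has label $i$. Choose $a_i$ with $e_i\in M_{a_i}^\sigma$. Since $\sigma_{a_i}=i$, the indices $a_i$ are distinct. So $Z$ is a failure, contradicting the assumption that $S$ satisfies the demand.
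\end{proof}

\section{Proofs Omitted from Section~\ref{sec:balls}}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Let $X$ and $Y$ be the sets on which $\pi$ is required to be $0$ and $1$, respectively. If one of them is empty, take a constant potential. Otherwise they are disjoint initial and final segments of $P_j$. The subpath $I$ from the last vertex of $X$ to the first vertex of $Y$ has $\mu_j(I)\ge d$. By Lemma~\ref{lem:clocks}(ii), any $K$ arc-disjoint $X$-$Y$ paths have total $c^\circ$-cost at least $d/\Gamma=K\delta$. By averaging, any $\kappa\ge K$ such paths have total $c^\circ$-cost at least $\kappa\delta$.

Consider the following linear program, with one variable for each $X$-$Y$ path $F$ in $D$:
\[
\max\Big\{\sum_F\big(1-c^\circ(F)/\delta\big)z_F\ :\ z\ge0,\ \ \sum_{F\ni e}z_F\le1\text{ for all }e\in A\Big\}.
\]
It is a minimum-cost flow problem, so it has an integral optimum, which is a family of $\kappa$ arc-disjoint paths. The optimal value is at most $\kappa$, and it is at most $0$ if $\kappa\ge K$. Hence it is at most $K$. By duality there is $y\in\mathbb{R}_{\ge0}^A$ with $y(A)\le K$ such that every $X$-$Y$ path has length at least $1$ with respect to $y+c^\circ/\delta$. Let $\pi(v)$ be the minimum of $1$ and the distance from $X$ to $v$ under these lengths. Then $\pi$ has the prescribed values, and $\pi(v)-\pi(u)-c^\circ(uv)/\delta\le y(uv)$ for every arc $uv$. So $\ex_\delta(\pi)\le K$.
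\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
\emph{Step 1: two level sets with few runs.} Since $c^\circ$ vanishes on $H$, the increases of $\varphi$ along a path $P_j$ sum to at most $E$. Its decreases therefore sum to at most $E+1$. The same holds for $\psi$, so
\[
\sum_j\sum_{uv\in P_j}|g(v)-g(u)|\le R(4E+2).
\]
The left-hand side is the integral over $x$ of the number of pairs $(j,e)$ such that $e\in P_j$ has exactly one end in $\{g\le x\}$. Hence there are $x_1\in[\frac12,\frac58]$ and $x_2\in[\frac78,1)$ for which this number is at most $8R(4E+2)$. Put
\[
X=V(H)\cap W\cap\{g\le x_1\},\qquad U=W\cap\{g\le x_2\}.
\]
Then $X\subseteq U$ and $c(H[U])\le C\delta$. Each of $X$ and $U$ has at most $\runs(W)+8R(4E+2)$ runs.

\emph{Step 2: the flow.} Let $Y=\{\varphi\ge\frac78\}$, which is disjoint from $X$. Over all $\kappa\ge0$ and all families of $\kappa$ arc-disjoint $X$-$Y$ paths, with union $\Phi$, minimize $c(\Phi)-\kappa\delta/8$. Comparison with the empty family gives $c(\Phi)\le\kappa\delta/8$. Along each path $\varphi$ rises by at least $\frac14$, and $c^\circ\le c$. Thus
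\[
\frac{\kappa}{4}\le\sum_{uv\in\Phi}\big(\varphi(v)-\varphi(u)\big)\le E+\frac{c(\Phi)}{\delta}\le E+\frac{\kappa}{8},
\]
so $\kappa\le8E\le p$.

Let $b$ be the vector of out-degrees minus in-degrees of $\Phi$. It is positive only on $X$ and negative only on $Y$, and $\sum_v|b_v|=2\kappa$. By flow decomposition, every arc set with this vector contains $\kappa$ arc-disjoint $X$-$Y$ paths, so it costs at least $c(\Phi)$. Hence $\Phi=\Phi_b$.

We need two more properties. First, no arc of $\Phi$ has its head in $X$, since otherwise one of the paths could be shortened. So the arcs of $H[X]$ are not reversed in $D_b$. Second,
\begin{equation}\label{eq:far}
\dist_{D_b}(X,Y)\ge\delta/8 .
\end{equation}
Indeed, augmenting $\Phi$ along a shorter path would give an arc set of cost less than $c(\Phi)+\delta/8$ that contains $\kappa+1$ arc-disjoint $X$-$Y$ paths, contrary to the choice of $\Phi$.

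\emph{Step 3: the balls.} Walk along each run of $X$. Select its first vertex, and thereafter select a vertex whenever the cost accumulated since the last selected vertex exceeds $\delta/16$. The runs have total cost at most $RC\delta$, so the set $N\subseteq X$ of selected vertices satisfies
\[
|N|\le\runs(X)+16RC\le\runs(W)+\Delta\le p .
\]
Let $\rho(v)=\dist_{D_b}(N,v)\in[0,\infty]$. Then $\rho\le\delta/16$ on $X$, and $\rho\ge\delta/8$ on $Y$ by~\eqref{eq:far}. Choose $x$ uniformly from $[\delta/16,\delta/8)$. The ball $\{\rho\le x\}$ contains $X$ and avoids $Y$.

An arc $uv\notin\Phi$ has $\rho(v)\le\rho(u)+c(uv)$, so it leaves the ball with probability at most $16c(uv)/\delta$. An arc $uv\in\Phi$ has $\rho(u)\le\rho(v)$, because its reverse has length $0$. So each of the $\kappa$ paths forming $\Phi$ leaves the ball at most once. Consequently there is a ball $B^+$ with $X\subseteq B^+\subseteq\{\varphi<\frac78\}$ that is left by at most $16C+8E$ arcs of $H[U]$.

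Now reverse all arcs of $D$ and repeat Steps 2 and 3 with $1-\psi$ in place of $\varphi$. The excess of $1-\psi$ in the reversed digraph equals that of $\psi$ in $D$, and the reversal exchanges the two forms of balls. We obtain a ball $B^-$ with $X\subseteq B^-\subseteq\{1-\psi<\frac78\}$ that is entered by at most $16C+8E$ arcs of $H[U]$.

\emph{Step 4: counting runs.} The set $W'=W\cap B^+\cap B^-$ satisfies $X\subseteq W'\subseteq U$. This gives the two inclusions of the lemma, and it shows that $W'=U\cap B^+\cap B^-$. A run of $U\cap B^+$ ends either where a run of $U$ ends or just before an arc of $H[U]$ that leaves $B^+$. A run of $W'$ starts either where a run of $U\cap B^+$ starts or just after an arc of $H[U]$ that enters $B^-$. Each arc lies on at most $R$ of the paths $P_j$, so
\[
\runs(W')\le\runs(U)+2R(16C+8E)\le\runs(W)+\Delta .\qedhere
\]
\end{proof}

\section{Proofs Omitted from Section~\ref{sec:apps}}

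\begin{proof}[Proof of Corollary~\ref{cor:apps}]
We reduce each problem to FTN with boundedly many demands of bounded width. Widths can be made equal by adding empty sets. Suppose first that the graph is directed.

(a) For the pair $(s_i,t_i)$, use the demand with $k_i$ copies of $M$ and $\ell_i-1$ copies of $A$. It is equivalent to the requirement by Menger's theorem.

(b) A flow of value $\ell_i$ exists if and only if no arc set of total capacity less than $\ell_i$ meets all $s_i$-$t_i$ paths. For every sequence $u_1,u_2,\dots$ of positive integers with sum less than $\ell_i$, including the empty sequence, use the demand whose $a$-th set consists of the arcs of capacity $u_a$. The failures of these demands are exactly the arc sets of total capacity less than $\ell_i$.

(c) Split each vertex $v$ into $v^{\mathrm{in}}$ and $v^{\mathrm{out}}$, joined by an arc of cost zero. Then require $\ell_i$ arc-disjoint paths from $s_i^{\mathrm{out}}$ to $t_i^{\mathrm{in}}$, as in (a) with $k_i=0$.

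If the graph is undirected, first replace each edge $uv$ by two new vertices $x$ and $y$ and the arcs $ux$, $vx$, $xy$, $yu$ and $yv$. The arc $xy$ represents the edge and has its cost and capacity. The other four arcs have cost zero. In (a) and (b), only the arcs that represent edges are placed in the sets of the demands. In (c), we apply the directed reduction to the new digraph. Paths between original vertices correspond to paths of the undirected graph, and a path uses $xy$ exactly when its counterpart uses the edge $uv$ in one of the two directions. So feasibility and cost are preserved.
\end{proof}

\end{document}
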